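\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\noindent\textbf{\LARGE Noncommutative Surfaces and Integral Currents}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

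\begin{abstract}
\noindent We determine the possible limits of hermitian matrices
$X_1,\dots,X_d$ whose commutators are bounded in trace norm and tend to
zero in operator norm. They are exactly the two-dimensional integral
cycles of finite area in $\R^d$. No surface, topology or bound on the
matrices is assumed. It follows that the Yang--Mills matrix action
$\Gamma$-converges to the Schild action. We also prove an isoperimetric
inequality for matrices, with the Euclidean constant in the limit, and
show that semiclassical limits of representations of $C$-algebras of any
genus are integer combinations of symplectic leaves.
\end{abstract}

\section*{Introduction}

A matrix regularization of a closed surface $\Sigma$ with an area form
$\omega$ replaces functions by $N\times N$ matrices in such a way that,
for large $N$, products become products and Poisson brackets become
rescaled commutators. A map $x:\Sigma\to\R^d$ turns into a tuple $X$ of
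hermitian matrices. Writing $F_{jk}=-i[X_j,X_k]$, the area of $x$ and its
Schild action $\int\sum_{j<k}\{x_j,x_k\}^2\omega$ turn into
\[
 A(X)=2\pi\Tr\Big(\sum_{j<k}F_{jk}^2\Big)^{1/2},\qquad
 E(X)=4\pi^2N\sum_{j<k}\Tr F_{jk}^2 .
\]
This substitution is the basis of the matrix models of
\cite{Hop82,dWHN88,BFSS97,IKKT97}.

Regularizations were found for the sphere in \cite{Hop82} (see also
\cite{Mad92}), for the torus in \cite{FFZ89}, and for every genus in
\cite{KL92,BMS94}. Arnlind, Bordemann, Hofer, Hoppe and Shimada
\cite{ABHHS07} proposed to obtain them from the equation $C=0$ of a
surface in $\R^3$, as representations of a \emph{$C$-algebra}. They
classified the hermitian representations for a family of spheres and
tori, and saw the change of topology in the eigenvalues, as predicted in
\cite{Shi04}. Representations of small dimension in higher genus are given
in \cite{Arn19}.

These constructions lead from a surface to matrices, and recent work on
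the large $N$ limit such as \cite{GLR26} also starts from a given
membrane. A matrix model, however, ranges over all matrices. To regard it
as a theory of surfaces one needs the converse, namely that large matrices
of bounded action must describe a surface. There are recipes for
extracting a shape from given matrices, by the index of a Dirac operator
\cite{HL10,BD12} or by coherent states \cite{Ish15,SS16}. To our
knowledge, none has been shown to converge under a bound on the action
alone.

We attach to $X$ the current
\[
 T_X(\vphi)=2\pi\sum_{j<k}\Tr\big(\vphi_{jk}(X)F_{jk}\big),\qquad
 \vphi=\sum_{j<k}\vphi_{jk}\,dy_j\wedge dy_k ,
\]
where $\vphi_{jk}(X)$ is symmetrically ordered. Its moments are the
membrane charges of matrix theory \cite{Tay01,Mye99}. For a fixed tuple of
operators with trace class commutators the same expression was studied by
Helton and Howe \cite{HH75} and by Carey and Pincus \cite{CP85}. In that
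theory the multiplicity is a Fredholm index away from the essential
spectrum, and need not be an integer on it.

Our main result is that \emph{if $A(X^n)$ is bounded and the commutators
tend to zero in operator norm, then a subsequence of $T_{X^n}$ converges
to an integral cycle of area at most $\liminf A(X^n)$, and every integral
cycle of finite area is obtained in this way with equality} (Theorem
\ref{thm:main} and Corollary \ref{cor:all}). An integral cycle is a closed
oriented rectifiable surface with integer multiplicities. The hypothesis
holds whenever $E$ is bounded and $N\to\infty$. The statement is an
analogue for matrices of the Federer--Fleming compactness theorem
\cite{FF60}, and is modelled on the results for Ginzburg--Landau vortices
in \cite{JS02,ABO05}.

\vspace{0.3cm}

\noindent Section \ref{sec:current} sets up the functional calculus.
Section \ref{sec:index} contains the central estimate. It compares the
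index of \cite{HL10,BD12} with a noncommutative solid angle, uniformly in
the size and the norm of the matrices, and settles the case $d=3$. Section
\ref{sec:codim} reduces the general case to this one by slicing.

In Section \ref{sec:gamma} we compute the $\Gamma$-limit of $E$. In
Section \ref{sec:iso} we prove the isoperimetric inequality and deduce
that the fuzzy sphere minimizes the Myers potential among all matrices, to
leading order in $N$. Section \ref{sec:time} applies the compactness
theorem to solutions of the matrix equations of motion. Section
\ref{sec:Calg} returns to the $C$-algebras and describes the limits of
their representations for an arbitrary polynomial, singular level sets
included.

\section{The current of a matrix configuration}\label{sec:current}

Let $d\geq3$. A \emph{configuration} is a tuple $X=(X_1,\dots,X_d)$ of
hermitian $N\times N$ matrices. We write $\|\cdot\|_1$, $\|\cdot\|_2$ and
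$\|\cdot\|=\|\cdot\|_\infty$ for the trace, Hilbert--Schmidt and operator
norms, and $\|F\|_q=\max_{j,k}\|F_{jk}\|_q$. The letter $c$ denotes
constants independent of $X$ and $N$. Since $A(X)/2\pi$ is the trace norm
of the column formed by the $F_{jk}$, $j<k$, we have
\begin{equation}\label{eq:basic}
\begin{gathered}
 2\pi\|F\|_1\leq A(X)\leq c\|F\|_1,\qquad A(X)^2\leq E(X),\\
 \|F\|_\infty^2\leq\|F\|_2^2\leq
 \min\Big(\frac{E(X)}{4\pi^2N},\ \|F\|_\infty\|F\|_1\Big).
\end{gathered}
\end{equation}

\begin{definition}
A sequence of configurations $X^n$, of arbitrary sizes $N_n$, is
\emph{semiclassical} if $A(X^n)$ is bounded and $\|F^n\|_\infty\to0$.
\end{definition}

\noindent By \eqref{eq:basic}, a sequence with $N_n\to\infty$ and bounded
$E(X^n)$ is semiclassical.

A current of finite mass is a functional
$T(\vphi)=\sum_{j<k}\int\vphi_{jk}\,dT_{jk}$ on smooth compactly supported
real $2$-forms, where the $T_{jk}$ are finite real measures. We denote by
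$|T|$ its total variation for the Euclidean norm, and put
$\M(T)=|T|(\R^d)$. It is a \emph{cycle} if $T(d\alpha)=0$ for all
compactly supported $1$-forms $\alpha$. It is an \emph{integral cycle} if,
in addition, it is integration over an oriented countably $2$-rectifiable
set with an integer multiplicity. Then $\M(T)$ is the area counted with
multiplicity. The support need not be compact.

Let $\W=\mathbb{C}+C_c^\infty(\R^d)$. For
$f(y)=\int\hat f(\xi)e^{i\xi\cdot y}d\xi$ in $\W$, where constants
contribute a point mass to $\hat f$, Weyl's prescription is
\[
 f(X)=\int\hat f(\xi)\,e^{i\xi\cdot X}d\xi .
\]
It is hermitian for real $f$. This defines $T_X$, and we also put
$\mu_X(f)=N^{-1}\Tr f(X)$. Convergence of $T_X$ and $\mu_X$ always means
convergence on each smooth compactly supported form or function. As
$\|f(X)\|\leq\int|\hat f|$, these functionals are equicontinuous for a
separable norm when $A(X)$ is bounded. We may therefore extract convergent
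subsequences and use diagonal arguments.

We shall need the linear maps
\[
 \DD_jf(B)=\int i\xi_j\hat f(\xi)\int_0^1e^{is\xi\cdot X}B\,e^{i(1-s)\xi\cdot X}ds\,d\xi .
\]
They satisfy $\|\DD_jf(B)\|_q\leq c\|B\|_q$ and
$\DD_jf(1)=(\partial_jf)(X)$. Duhamel's formula and the substitution
$s\mapsto1-s$ give
\begin{equation}\label{eq:D}
 [f(X),B]=\sum_j\DD_jf([X_j,B]),\qquad
 \Tr\big(B'\,\DD_jf(B)\big)=\Tr\big(\DD_jf(B')\,B\big).
\end{equation}

\begin{lemma}\label{lem:calc}
Let $f,g,h\in\W$. With constants depending on these functions,
\begin{enumerate}[(i)]
\item $\|f(X)g(X)-(fg)(X)\|_q\leq c\|F\|_q$, where $c$ is unchanged if $f$
and $g$ are translated separately;
\item $\|X_jf(X)-(y_jf)(X)\|\leq c\|F\|_\infty$ if $f$ has compact support;
\item $\big|{-2\pi i}\Tr\big(f(X)[g(X),h(X)]\big)-T_X(f\,dg\wedge dh)\big|
\leq c\|F\|_\infty\|F\|_1$;
\item $T_X(dg\wedge dy_k)=0$.
\end{enumerate}
\end{lemma}

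\begin{proof}
For hermitian $P,Q$, the derivative of $e^{-is(P+Q)}e^{isP}e^{isQ}$ is
$ie^{-is(P+Q)}[e^{isP},Q]e^{isQ}$. Hence
$\|e^{iP}e^{iQ}-e^{i(P+Q)}\|_q\leq\frac12\|[P,Q]\|_q$. Integrating this
against $|\hat f(\xi)||\hat g(\eta)|$ proves (i). Applying it twice gives
\begin{equation}\label{eq:Dg}
 \|\DD_jg(f(X))-(f\partial_jg)(X)\|\leq c\|F\|_\infty .
\end{equation}
For (ii), integration by parts yields
$(y_jf)(X)=\int\hat f(\xi)\int_0^1e^{is\xi\cdot X}X_je^{i(1-s)\xi\cdot X}ds\,d\xi$,
and $\|[e^{is\xi\cdot X},X_j]\|\leq c|\xi|\|F\|_\infty$. By \eqref{eq:D},
\[
 -i\Tr\big(f(X)[g(X),h(X)]\big)=\sum_{j,k}\Tr\big(\DD_kh(\DD_jg(f(X)))\,F_{jk}\big),
\]
so (iii) follows from \eqref{eq:Dg}. Finally
$0=\Tr[g(X),X_k]=i\sum_j\Tr((\partial_jg)(X)F_{jk})$, which is (iv).
\end{proof}

\begin{lemma}\label{lem:mass}
Let $X^n$ be semiclassical. Every limit of $\mu_{X^n}$ is a positive
measure of mass at most $1$. Every limit $T$ of $T_{X^n}$ is a cycle with
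$\M(T)\leq\liminf A(X^n)$. More generally, let
$a_1^n,\dots,a_I^n\in\R^d$ have mutual distances tending to infinity, and
let $T_{X^n-a_i^n}\to T_i$. Then $\sum_i\M(T_i)\leq\liminf A(X^n)$.
\end{lemma}

\begin{proof}
If $0\leq f\leq1$, then $f+\eps$ and $1-f+\eps$ are squares of real
elements of $\W$, so Lemma \ref{lem:calc}(i) gives the first claim. Take
test forms $\vphi^i$ with $|\vphi^i|<1$ and put
\[
 \psi=\sum_i\vphi^i(\cdot-a_i^n),\qquad
 g=1+\sum_i\big(\sqrt{1-|\vphi^i|^2}-1\big)(\cdot-a_i^n).
\]
For large $n$ the supports are disjoint, so $|\psi|^2+g^2=1$. Lemma
\ref{lem:calc}(i) gives $\sum_{j<k}\psi_{jk}(X^n)^2\leq1+o(1)$. Thus the
row formed by the $\psi_{jk}(X^n)$ has norm at most $1+o(1)$, and
\[
 \sum_iT_{X^n-a_i^n}(\vphi^i)=T_{X^n}(\psi)\leq(1+o(1))A(X^n).
\]
This proves the mass bounds. The limits are cycles by Lemma
\ref{lem:calc}(iv).
\end{proof}

\noindent Fix a semiclassical sequence with $T_{X^n}\to T$. Let
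$\mathcal{Q}$ be the $C^*$-algebra of bounded sequences of
$N_n\times N_n$ matrices modulo those tending to zero in norm, and denote
classes by $[B^n]$. By Lemma \ref{lem:calc}(i), $\Pi(f)=[f(X^n)]$ is a
unital $*$-homomorphism $\W\to\mathcal{Q}$. It is contractive for the
supremum norm, because $\sqrt{b^2-|f|^2}\in\W$ when $b>\sup|f|$. Hence it
extends to $\mathbb{C}+C_0(\R^d)$. For $x\in\R^d$ we put
\[
 H_x=\sum_j(X_j-x_j)^2 .
\]

\begin{lemma}\label{lem:limit}
\begin{enumerate}[(i)]
\item If $[B^n]=\Pi(b)$ with $b\in C_0(\R^d)$, then
$2\pi\Tr(B^nF^n_{jk})\to\int b\,dT_{jk}$.
\item If $k\in C_0[0,\infty)$, then $[k(H_x^n)]=\Pi\big(k(|\cdot-x|^2)\big)$.
\item Let $\Phi:\R^d\to\R^3$ have components in $\W$. Then $Y^n=\Phi(X^n)$
is semiclassical, and $T_{Y^n}(\vphi)\to T(\Phi^*\vphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), approximate $b$ uniformly by test functions and use the bound on
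$\|F^n\|_1$.

For (ii) we may take $x=0$. Let $R=(1+H_0)^{-1}$ and
$r(y)=(1+|y|^2)^{-1}$. Since $\|RX_j\|\leq1$, two applications of Lemma
\ref{lem:calc}(ii) give, for $f\in C_c^\infty$,
\[
 R\,(f/r)(X)=R(1+H_0)f(X)+o(1)=f(X)+o(1).
\]
Thus $[R]\Pi(f)=\Pi(rf)$ for all $f\in C_c^\infty$. Take
$f=\chi(\cdot/L)$ with $\chi(0)=1$. From
$\|R(1-e^{i\xi\cdot X})\|\leq\|R\,\xi\cdot X\|\leq c|\xi|$ we get
$\|R(1-f(X))\|\leq c/L$. Letting $L\to\infty$ gives $[R]=\Pi(r)$, and
$k(H_0)$ is a continuous function of $R$.

In (iii), $Y^n$ is semiclassical by Lemma \ref{lem:calc}(i). It is bounded
in norm, so the integral defining $\psi(Y^n)$ converges in the algebra of
bounded sequences, and
$[\psi(Y^n)]=\int\hat\psi(\eta)\Pi(e^{i\eta\cdot\Phi})d\eta=\Pi(\psi\circ\Phi)$.
Now apply Lemma \ref{lem:calc}(iii) to $\psi\circ\Phi$, $\Phi_j$ and
$\Phi_k$.
\end{proof}

\section{The index and the solid angle in $\R^3$}\label{sec:index}

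In this section $d=3$ and $(F_1,F_2,F_3)=(F_{23},F_{31},F_{12})$. Let
$\sigma_l$ be the Pauli matrices, let $Z_l=X_l-x_l$, and put
\[
 D_x=\sum_l\sigma_l\otimes Z_l,\qquad\text{so that}\qquad
 D_x^2=1\otimes H_x-\sum_l\sigma_l\otimes F_l .
\]
The \emph{index} $\ind_X(x)$ of \cite{HL10,BD12} is half the signature of
$D_x$. It is an integer wherever $D_x$ is invertible, which is almost
everywhere, since $\det D_x$ is a non-zero polynomial. We compare it with
\[
 \Omega_m(x)=\frac12\sum_l\frac{\partial}{\partial x_l}
 \Tr\big(F_l\,(H_x+m^2)^{-1/2}\big),\qquad m\geq0 .
\]
For $m=0$ we exclude the finitely many joint eigenvalues of $X$, outside
which $H_x$ is invertible. The function $\Omega_0$ is a matrix version of
Gauss' integral for the winding number of a closed surface around $x$. We
also define
\[
 \Vol(X)=\frac{2\pi}3\sum_l\Tr(X_lF_l)=-2\pi i\Tr\big(X_1[X_2,X_3]\big).
\]

Since $H_x$ may have arbitrarily many small eigenvalues, we average over
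$x$. The next lemma is a form of the diamagnetic inequality
(cf.\ \cite{Sim79}).

\begin{lemma}\label{lem:average}
If $k(\lambda)=\int_0^\infty e^{-t\lambda}dw(t)$ with a positive measure
$w$ on $(0,\infty)$, then
\[
 \Big\|\int_{\R^3}k(H_x)\,dx\Big\|\leq\int_{\R^3}k(|x|^2)\,dx .
\]
\end{lemma}

\begin{proof}
It suffices to treat $k(\lambda)=e^{-t\lambda}$. Each factor of the
Trotter product
$P_p(x)=(e^{-tZ_1^2/p}e^{-tZ_2^2/p}e^{-tZ_3^2/p})^p$ is a Gaussian average
of unitaries $e^{i\gamma Z_l}$. Hence
$P_p(x)=\mathbb{E}(Ue^{-ib\cdot x})$, where the random unitary $U$ and the
Gaussian vector $b$ do not depend on $x$, and
$\mathbb{E}e^{-ib\cdot x}=e^{-t|x|^2}$. The Fourier transform of a
Gaussian is positive, so
\[
 \Big\|\int e^{-\eps|x|^2}P_p(x)\,dx\Big\|
 \leq\mathbb{E}\int e^{-\eps|x|^2-ib\cdot x}dx\leq\int e^{-t|x|^2}dx .
\]
Let $p\to\infty$, using $\|P_p\|\leq1$, and then let $\eps\to0$.
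\end{proof}

\noindent We use this together with the following inequality, valid for
hermitian matrix functions $P_x,Q_x$ and a constant matrix $B$:
\begin{equation}\label{eq:sandwich}
 \int\|P_xBQ_x\|_1dx\leq\|B\|_1\,\Big\|\int P_x^2dx\Big\|^{1/2}\Big\|\int Q_x^2dx\Big\|^{1/2}.
\end{equation}
For $B$ of rank one it is the Cauchy--Schwarz inequality. The general case
follows from the singular value decomposition.

\begin{lemma}\label{lem:Omega}
For $m>0$,
\begin{enumerate}[(i)]
\item $|\Omega_m|\leq cm^{-2}\|F\|_1$ and $|\nabla\Omega_m|\leq cm^{-3}\|F\|_1$;
\item $\int_{\R^3}|\Omega_m-\Omega_0|\,dx\leq cm\|F\|_1$;
\item $\int_{|x|<L}\Omega_m\,dx\to\Vol(X)$ as $L\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $(H_x+m^2)^{-1/2}=\frac2\pi\int_0^\infty R\,ds$, where
$R=(H_x+r^2)^{-1}$ and $r^2=m^2+s^2$. Now $\partial_lR=2RZ_lR$,
$\|R\|\leq r^{-2}$ and $\|Z_lR\|\leq r^{-1}$. The first and second
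derivatives of $R$ are therefore bounded by $cr^{-3}$ and $cr^{-4}$.
Integrate over $s$.

(ii) We use
\[
 (H_x+m^2)^{-1/2}=\int_0^\infty e^{-tm^2}e^{-tH_x}\frac{dt}{\sqrt{\pi t}},\qquad
 \partial_le^{-tH_x}=2\int_0^te^{-sH_x}Z_le^{-(t-s)H_x}ds .
\]
As $Z_l^2\leq H_x$, and one of $s$ and $t-s$ is at least $t/2$, the matrix
$e^{-sH_x/2}Z_le^{-(t-s)H_x/2}$ has norm at most $2t^{-1/2}$. By
\eqref{eq:sandwich} and Lemma \ref{lem:average},
\[
 \int\big|\Tr(F_l\,\partial_le^{-tH_x})\big|dx
 \leq\frac{c\|F\|_1}{\sqrt t}\int_0^t\frac{ds}{s^{3/4}(t-s)^{3/4}}
 \leq\frac{c\|F\|_1}t .
\]
The claim follows from $\int_0^\infty(1-e^{-tm^2})t^{-3/2}dt=2\sqrt\pi\,m$.

(iii) For fixed $X$ and large $x$,
$(H_x+m^2)^{-1/2}=|x|^{-1}+|x|^{-3}x\cdot X+O(|x|^{-3})$. Apply the
divergence theorem and use $\Tr F_l=0$.
\end{proof}

\noindent Integrality enters through the next lemma. Its proof rests on
the fact that an almost unitary matrix with real spectrum is almost a
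hermitian involution, with bounds that do not involve its size.

\begin{lemma}\label{lem:signature}
Let $H_x$ be invertible, $S=H_x^{-1/2}$ and
$K=\sum_l\sigma_l\otimes SF_lS$. If $\|K\|_2\leq\frac12$, then $D_x$ is
invertible and
\[
 |\ind_X(x)-\Omega_0(x)|\leq6\|K\|_2^2 .
\]
\end{lemma}

\begin{proof}
Write $S$ also for $1\otimes S$, and put $G=D_xS$. Then $G^*G=1-K$, and
$\Tr G=0$ because the Pauli matrices are traceless. The matrix $G$ is
similar to $S^{1/2}D_xS^{1/2}$. Its eigenvalues $\lambda_k$ are thus real,
and $\sum\sgn\lambda_k=2\ind_X(x)$ by Sylvester's law of inertia. The
spectrum of $G^*G$ lies in $[\frac12,\frac32]$, and hence so do the
$\lambda_k^2$. In particular $D_x$ is invertible.

Choose an orthonormal basis in which $G=\Lambda+U$, with $\Lambda$
diagonal and $U$ strictly upper triangular. Let $h(t)=t-1-\log t$. On
$[\frac12,\frac32]$ we have $\frac29(t-1)^2\leq h(t)\leq2(t-1)^2$. Since
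$\Tr G^*G=\sum\lambda_k^2+\|U\|_2^2$ and $\det G^*G=\prod\lambda_k^2$,
\[
 \sum_kh(\lambda_k^2)+\|U\|_2^2=\Tr h(G^*G)\leq2\|K\|_2^2 .
\]
Consequently
\begin{equation}\label{eq:schur}
 \|U\|_2^2\leq2\|K\|_2^2,\qquad\sum_k(1-\lambda_k^2)^2\leq9\|K\|_2^2 .
\end{equation}
For real $\lambda\neq0$,
\[
 \big|\sgn\lambda-\lambda-\tfrac12\lambda(1-\lambda^2)\big|
 =\tfrac12(1-|\lambda|)^2(2+|\lambda|)\leq(1-\lambda^2)^2 .
\]
Summing over the eigenvalues and using $\sum\lambda_k=0$, we obtain
\begin{equation}\label{eq:s1}
 \Big|4\ind_X(x)-\sum_k\lambda_k(1-\lambda_k^2)\Big|\leq18\|K\|_2^2 .
\end{equation}
The diagonal of $G^*G=1-K$ reads $1-\lambda_k^2=K_{kk}+(U^*U)_{kk}$, so
\[
 \sum_k\lambda_k(1-\lambda_k^2)=\Tr(GK)-\Tr(UK)+\Tr(\Lambda U^*U).
\]
By \eqref{eq:schur} and $\sqrt2+\sqrt6<4$,
\begin{equation}\label{eq:s2}
 \Big|\sum_k\lambda_k(1-\lambda_k^2)-\Tr(GK)\Big|\leq4\|K\|_2^2 .
\end{equation}

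Now pass to an eigenbasis of $H_x$, with eigenvalues $r_a^2$, $r_a>0$, and
regard $D=D_x$ and $G$ as arrays of $2\times2$ blocks. The formula for the
derivative of a matrix function gives
\[
 (\partial_lS)_{ab}=\frac{2(Z_l)_{ab}}{r_ar_b(r_a+r_b)} .
\]
Hence $4\Omega_0(x)=\Tr(G'K)$, where $G'_{ab}=2D_{ab}/(r_a+r_b)$. Since
$G_{ab}=D_{ab}/r_b$,
\[
 (G-G')_{ab}=\frac{r_a}{r_a+r_b}\,(G-G^*)_{ab} .
\]
Therefore $\|G-G'\|_2\leq\|U-U^*\|_2\leq2\|K\|_2$, and
$|\Tr(GK)-4\Omega_0(x)|\leq2\|K\|_2^2$. Adding \eqref{eq:s1} and
\eqref{eq:s2} proves the lemma.
\end{proof}

\begin{proposition}\label{prop:key}
Every triple of hermitian matrices satisfies
\[
 \int_{\R^3}\min\big(1,|\ind_X-\Omega_0|\big)\,dx\leq c\,\|F\|_1^{1/2}\|F\|_2 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:signature} the integrand is at most
$6\min(1,\|K\|_2^2)$, and $\|K\|_2^2=2\sum_l\|SF_lS\|_2^2$. We may assume
$F\neq0$. Write $S=S_-+S_+$, where $S_-$ and $S_+$ are the parts of $S$ on
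the spectral subspaces $H_x\leq m^2$ and $H_x>m^2$. Then
\[
 S_-^2\leq2\big(H_x^{-1}-(H_x+m^2)^{-1}\big),\qquad
 S_+^4\leq4(H_x+m^2)^{-2},\qquad\|S_+\|\leq m^{-1}.
\]
Lemma \ref{lem:average} gives $\|\int S_-^2dx\|\leq cm$ and
$\|\int S_+^4dx\|\leq c/m$. By \eqref{eq:sandwich},
$\int\|S_-F_lS_-\|_2dx\leq cm\|F\|_1$. Moreover
\[
 \|S_+F_lS_-\|_2^2=\|S_-F_lS_+\|_2^2\leq m^{-2}\Tr(S_-^2F_l^2),\qquad
 \|S_+F_lS_+\|_2^2\leq\Tr(S_+^4F_l^2),
\]
and the integrals of these terms are at most $c\|F\|_2^2/m$. Since
$\min(1,(a+b)^2)\leq2a+4b^2$ for $a,b\geq0$, the integral in question is
at most $c(m\|F\|_1+\|F\|_2^2/m)$. Take $m=\|F\|_2\|F\|_1^{-1/2}$.
\end{proof}

\noindent Let $p_m(x)=\frac3{4\pi}m^2(|x|^2+m^2)^{-5/2}$. This is a
probability density, and its convolution with $|x|^{-1}$ is
$(|x|^2+m^2)^{-1/2}$. We write $\vec T=(T_{23},T_{31},T_{12})$.

\begin{theorem}\label{thm:three}
Let $X^n$ be a semiclassical sequence of triples with $T_{X^n}\to T$. Then
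$\vec T=-\nabla u$ for an integer-valued function $u\in L^1(\R^3)$.
Moreover $\ind_{X^n}\to u$ locally in measure, and $\Omega_m^n\to u*p_m$
locally uniformly for each $m>0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:mass}, $\vec T$ is a finite measure with vanishing curl.
Hence $u=\frac1{4\pi}\operatorname{div}(|x|^{-1}*\vec T)$ belongs to
$L^1+L^2$ and satisfies $\nabla u=-\vec T$. By Lemma \ref{lem:limit}(i)
and (ii),
\[
 2\pi\Tr\big(F_l^n(H_x^n+m^2)^{-1/2}\big)\longrightarrow
 \int(|y-x|^2+m^2)^{-1/2}\,d\vec T_l(y)
\]
pointwise and boundedly in $x$. Thus $\Omega_m^n\to u*p_m$ as
distributions, and locally uniformly by Lemma \ref{lem:Omega}(i). Letting
$m\to0$ and using Lemma \ref{lem:Omega}(ii), we find that
$\Omega_0^n\to u$ in $L^1_{\rm loc}$.

By \eqref{eq:basic}, $\|F^n\|_2\to0$. Proposition \ref{prop:key} then
shows that $\ind_{X^n}\to u$ locally in measure, so $u$ is integer-valued.
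An integer-valued function in $L^1+L^2$ vanishes outside a set of finite
measure, and is therefore integrable.
\end{proof}

\section{Integrality in arbitrary codimension}\label{sec:codim}

Let $T$ be a cycle of finite mass and $P:\R^d\to\R^2$ an orthogonal
projection. The slices $\langle T,P,z\rangle$ are finite real measures,
determined for almost every $z\in\R^2$ by
\[
 \int\eta(z)\,\langle T,P,z\rangle(f)\,dz=T\big(f\,(\eta\circ P)\,dP_1\wedge dP_2\big),
\]
see \cite[4.3]{Fed69}. We use the rectifiable slices theorem of White
\cite{Whi99}, in the form proved in \cite{Jer02}: \emph{a normal current
is rectifiable with integer multiplicity if, for every such $P$, almost
every slice is a finite sum of point masses with integer weights.} Here
normal means that the current and its boundary have finite mass. If the
support of $T$ is not compact, one applies this to the restriction of $T$
to $|y|<L$, which is normal for almost every $L$.

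\begin{theorem}\label{thm:main}
Every semiclassical sequence has a subsequence along which $T_{X^n}$
converges. If $T_{X^n}\to T$, then $T$ is an integral cycle and
$\M(T)\leq\liminf A(X^n)$.
\end{theorem}

\begin{proof}
By Section \ref{sec:current}, only integrality remains to be shown. Fix
$P$ and a closed box $B$ with rational vertices. Choose $g\in C_c^\infty$
with $0\leq g\leq1$ and $\{g=1\}=B$, and a real $\chi\in C_c^\infty$ equal
to $1$ near the support of $g$. Put $\Phi=(\chi P_1,\chi P_2,g)$.

By Lemma \ref{lem:limit}(iii) and Theorem \ref{thm:three}, the current
$\vphi\mapsto T(\Phi^*\vphi)$ on $\R^2\times\R$ is given by $-\nabla u$,
where $u(z,s)$ is integer-valued and of bounded variation. For almost
every $z$ the function $u(z,\cdot)$ has the same two properties
\cite[Section 3.11]{AFP00}. Hence $\tau_z=-\partial_su(z,\cdot)$ is a
finite sum of point masses with integer weights.

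If $\psi\in C_c^\infty(0,\infty)$, then $\chi=1$ near the support of
$\psi\circ g$, so
\[
 \Phi^*\big(\eta(z)\psi(s)\,dz_1\wedge dz_2\big)=(\eta\circ P)(\psi\circ g)\,dP_1\wedge dP_2 .
\]
Therefore $\langle T,P,z\rangle(\psi\circ g)=\tau_z(\psi)$ for almost
every $z$. Let $\psi$ run through a bounded sequence converging pointwise
to the indicator function of $\{1\}$. This gives
\[
 \langle T,P,z\rangle(B)=\tau_z(\{1\})\in\Z .
\]

There are countably many boxes $B$, so almost every slice takes integer
values on all of them. Shrinking boxes to a point shows that its atoms
have integer weights, and so are finite in number. The non-atomic part
also takes integer values on the boxes. Its total variation on every
sufficiently small box is less than $1$, so it vanishes. The rectifiable
slices theorem completes the proof.
\end{proof}

\section{The limit of the matrix action}\label{sec:gamma}

For a positive measure $\mu$ on $\R^d$ of mass at most $1$ and a current
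$T$, define
\[
 \Ec(\mu,T)=\int\Big|\frac{dT}{d\mu}\Big|^2d\mu
\]
if $T$ is an integral cycle which is absolutely continuous with respect to
$\mu$, and $\Ec(\mu,T)=\infty$ otherwise. In the first case write
$\mu=\rho|T|+\mu_s$, with $\mu_s$ singular to $|T|$. Then
\begin{equation}\label{eq:rho}
 \Ec(\mu,T)=\int\rho^{-1}d|T|\geq\M(T)^2 ,
\end{equation}
and for $T\neq0$ equality holds exactly when $\mu=|T|/\M(T)$.

By a \emph{smooth membrane} we mean a closed oriented surface $\Sigma$,
possibly disconnected, with a positive area form $\omega$ of total area
$1$ and a smooth map $x:\Sigma\to\R^d$. It defines a measure $x_*\omega$,
a cycle $x_\#\Sigma:\vphi\mapsto\int x^*\vphi$, and the action
$\int\sum_{j<k}\{x_j,x_k\}^2\omega$, where $\{f,g\}\omega=df\wedge dg$. If
$x$ is an embedding, this action equals $\Ec(x_*\omega,x_\#\Sigma)$.

\begin{lemma}\label{lem:toeplitz}
For every smooth membrane there are configurations $X^N$ of size $N$ such
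that $\mu_{X^N}\to x_*\omega$, $T_{X^N}\to x_\#\Sigma$, and $E(X^N)$
converges to the action.
\end{lemma}

\begin{proof}
Let $\Sigma$ be connected. Berezin--Toeplitz quantization by the powers of
a line bundle of degree one (\cite{BMS94}, \cite[Section 1]{Cha16})
provides, for every large $N$, a unital $*$-preserving linear map $Q_N$
from $C^\infty(\Sigma)$ to $N\times N$ matrices with
$\|Q_Nf\|\leq\sup|f|$ and
\begin{gather*}
 \|Q_Nf\,Q_Ng-Q_N(fg)\|\to0,\qquad N^{-1}\Tr Q_Nf\to\int f\omega,\\
 \big\|{-2\pi iN}[Q_Nf,Q_Ng]-Q_N\{f,g\}\big\|\to0 .
\end{gather*}
The sign in the last formula can be arranged by transposition. Put
$X_j^N=Q_Nx_j$. The argument for Lemma \ref{lem:limit}(iii) gives
$\|f(X^N)-Q_N(f\circ x)\|\to0$, and the three limits follow. If $\Sigma$
has components of areas $\alpha_i$, take the direct sum of such
configurations, with sizes $N_i$ satisfying $\sum N_i=N$ and
$N_i/N\to\alpha_i$.
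\end{proof}

\begin{lemma}\label{lem:smooth}
For every integral cycle $T$ there are smooth maps $x^i$ of closed
oriented surfaces $\Sigma_i$ such that $x^i_\#\Sigma_i\to T$ and the areas
of the $x^i$ converge to $\M(T)$.
\end{lemma}

\begin{proof}
Let $0<\eps<1$. By the slicing inequality there are arbitrarily large $L$
for which the restriction $T'$ of $T$ to $|y|<L$ is an integral current
with $\M(\partial T')\leq\eps$. By \cite[4.2.20]{Fed69} there are an
integral polyhedral chain $P$ and a diffeomorphism $f$, with Lipschitz
constant at most $1+\eps$ and $|f(y)-y|\leq\eps$, such that
\[
 \M(P-f_\#T')+\M(\partial P-f_\#\partial T')\leq\eps .
\]
The boundary $\partial P$ is a sum of closed polygons of total length at
most $3\eps$. Filling each with the cone from one of its vertices costs an
area of at most $9\eps^2$ in total. As $\eps\to0$ and $L\to\infty$, we
obtain polyhedral cycles converging to $T$ with upper limit of the masses
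at most $\M(T)$. By lower semicontinuity the masses converge to $\M(T)$.

Write such a cycle as a sum of oriented triangles of a simplicial complex,
repeated according to multiplicity. The sides can be grouped into pairs
which coincide in $\R^d$ and have opposite orientations. Gluing these
pairs produces a closed oriented surface with a piecewise affine map that
represents the cycle and has the same area. This map is Lipschitz for a
compatible smooth structure. Smooth approximations converging uniformly
and in $W^{1,2}$ have Jacobians converging in $L^1$, so their currents and
areas converge.
\end{proof}

\begin{theorem}\label{thm:gamma}
As $N\to\infty$, the functional $E$ $\Gamma$-converges to $\Ec$. More
precisely:
\begin{enumerate}[(i)]
\item If $N_n\to\infty$ and $E(X^n)$ is bounded, then
$(\mu_{X^n},T_{X^n})$ has a convergent subsequence.
\item If $N_n\to\infty$ and $(\mu_{X^n},T_{X^n})\to(\mu,T)$, then
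$\Ec(\mu,T)\leq\liminf E(X^n)$.
\item If $\Ec(\mu,T)<\infty$, there are configurations $X^N$ of every size
$N$ with $(\mu_{X^N},T_{X^N})\to(\mu,T)$ and $E(X^N)\to\Ec(\mu,T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) was noted in Section \ref{sec:current}. In (ii) we may assume
that $E(X^n)\to e<\infty$. Then $T$ is an integral cycle by Theorem
\ref{thm:main}. The Cauchy--Schwarz inequality gives
\[
 T_X(\vphi)^2\leq E(X)\,N^{-1}\sum_{j<k}\Tr\vphi_{jk}(X)^2 .
\]
By Lemma \ref{lem:calc}(i) this yields $T(\vphi)^2\leq e\int|\vphi|^2d\mu$.
Thus $T$ has a density in $L^2(\mu)$ of squared norm at most $e$.

For (iii), by (ii), Lemma \ref{lem:toeplitz} and a diagonal argument, it
suffices to approximate $(\mu,T)$ by smooth membranes whose actions have
upper limit at most $\Ec(\mu,T)$. We first simplify $\mu$. Truncation and
approximation give continuous functions $\rho'$, each bounded above and
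away from zero, with $\rho'\to\rho$ and $1/\rho'\to1/\rho$ in $L^1(|T|)$.
The measure $\mu_s$ is a limit of finite sums of point masses, and the
missing mass $1-\mu(\R^d)$ can be placed at a point tending to infinity.
After normalizing by a factor tending to $1$, we may thus assume that
$\mu$ is a probability measure, that $\mu_s$ is a finite sum of point
masses, and that $\rho$ and $1/\rho$ are bounded and continuous.

Take $x^i$ from Lemma \ref{lem:smooth}, with induced area densities
$dA_i$. Every weak limit of $x^i_*dA_i$ dominates $|T|$, and the total
masses converge to $\M(T)$. Hence $x^i_*dA_i\to|T|$ on bounded continuous
functions. Choose smooth positive area forms
$\omega_i\geq(\rho\circ x^i)\,dA_i$ such that the integral of the
difference tends to zero. Then $x^i_*\omega_i\to\rho|T|$, and
\[
 \int\sum_{j<k}\{x_j^i,x_k^i\}^2\omega_i=\int\frac{dA_i}{\omega_i}\,dA_i
 \leq\int\frac{dA_i}{\rho\circ x^i}\longrightarrow\int\rho^{-1}d|T| .
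\]
For each point mass of $\mu_s$, add a sphere of that area with a constant
map. Finally rescale the area form by a factor tending to $1$, so that the
total area is $1$.
\end{proof}

\begin{corollary}\label{cor:all}
Every integral cycle $T$ is the limit of $T_{X^N}$ for a semiclassical
sequence with $A(X^N)\to\M(T)$.
\end{corollary}

\begin{proof}
For $T=0$ take $X^N=0$. Otherwise apply Theorem \ref{thm:gamma}(iii) with
$\mu=|T|/\M(T)$, and use $A^2\leq E$ and Lemma \ref{lem:mass}.
\end{proof}

\section{The isoperimetric inequality and the fuzzy sphere}\label{sec:iso}

We return to $d=3$. The Euclidean isoperimetric inequality
\cite[Chapter 14]{Mag12}, applied to the sets $\{\pm u\geq k\}$, $k\geq1$,
shows that an integer-valued $u\in L^1(\R^3)$ with $\nabla u=-\vec T$
satisfies
\begin{equation}\label{eq:iso}
 \int|u|\,dx\leq\frac{\M(T)^{3/2}}{6\sqrt\pi} .
\end{equation}
For $u\neq0$, equality holds only if $u$ or $-u$ is the indicator function
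of a ball. The functional $\Vol(X)$ is not continuous for our notion of
convergence, since the matrices may be unbounded. It is controlled by the
global estimates of Section \ref{sec:index}.

\begin{theorem}\label{thm:iso}
\begin{enumerate}[(i)]
\item There is a universal constant $c$ such that hermitian matrices of
any size satisfy $|\Vol(X)|\leq cA(X)^{3/2}$ and
\[
 \big|\Tr(X_1[X_2,X_3])\big|^2\leq c\,\|[X_2,X_3]\|_1\|[X_3,X_1]\|_1\|[X_1,X_2]\|_1 .
\]
\item If $X^n$ is semiclassical, $A(X^n)\to a$ and $\Vol(X^n)\to v$, then
$36\pi v^2\leq a^3$.
\item If equality holds in (ii) and $v>0$, then, along a subsequence and
after translations, $T_{X^n}$ converges to the outward oriented round
sphere of area $a$.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{prop:key} and Lemma \ref{lem:Omega}(ii) give
\begin{equation}\label{eq:dist}
 \int\dist(\Omega_m,\Z)\,dx\leq c\big(m\|F\|_1+\|F\|_1^{1/2}\|F\|_2\big).
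\end{equation}

(i) Let $F\neq0$, and let $m$ be a sufficiently large fixed multiple of
$\|F\|_1^{1/2}$. Then $|\Omega_m|\leq\frac12$ by Lemma \ref{lem:Omega}(i),
so $|\Omega_m|=\dist(\Omega_m,\Z)$. Thus
$\int|\Omega_m|\leq c\|F\|_1^{3/2}$, and Lemma \ref{lem:Omega}(iii) gives
the first inequality. The second is trivial if one commutator vanishes.
Otherwise, rescale the $X_j$ separately so that all three commutators have
trace norm $1$, and apply the first.

(ii) Replacing $X$ by $-X$ if necessary, assume $v\geq0$. Constants may
now depend on $a$. Fix $0<m<1$. By the proof of (i) and Lemma
\ref{lem:Omega}, the functions $\Omega_m^n$ are bounded in $L^1$, are
uniformly Lipschitz, and have integral $\Vol(X^n)$. The set
$\{|\Omega_m^n|\geq\frac12\}$ is therefore covered by a bounded number of
unit balls. Passing to a subsequence and merging balls, we cover it by
balls of a fixed radius whose centres $a_1^n,\dots,a_I^n$ have mutual
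distances tending to infinity.

We may assume that $T_{X^n-a_i^n}\to T_i$. Let $u_i$ be the functions
given by Theorem \ref{thm:three}, and $u_i^+$ their positive parts. On the
$i$-th ball, translated to the origin, $\Omega_m^n$ converges uniformly to
$u_i*p_m$. Outside the balls, $|\Omega_m^n|=\dist(\Omega_m^n,\Z)$. Hence
\eqref{eq:dist} and \eqref{eq:iso} give
\begin{equation}\label{eq:profiles}
 v\leq\sum_i\int u_i^+dx+cm\leq\frac1{6\sqrt\pi}\sum_i\M(T_i)^{3/2}+cm .
\end{equation}
By Lemma \ref{lem:mass}, $\sum_i\M(T_i)\leq a$. As $m$ was arbitrary, (ii)
follows.

(iii) Let $m$ be small and let $T_1$ have the largest mass. Since
$\sum\M(T_i)^{3/2}\leq a\M(T_1)^{1/2}$, \eqref{eq:profiles} implies
$\M(T_1)\geq a-cm$. The other masses then add up to at most $cm$, and so
$\int u_1^+\geq v-cm$. Fix one value of $m$ with $cm<a/2$, together with
its subsequence, its centres $a_1^n$ and its function $u_1$.

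Repeat the construction within this subsequence for any $m'<m$. The new
dominant cycle also has mass greater than $a/2$. By Lemma \ref{lem:mass}
its centres stay at bounded distance from $a_1^n$, so it is a translate of
$T_1$. Hence $\int u_1^+\geq v-cm'$ for every $m'<m$. As $\M(T_1)\leq a$,
equality holds in \eqref{eq:iso}, and $u_1$ is the indicator function of a
ball of volume $v$.
\end{proof}

\noindent As an application, consider the potential
\[
 V(X)=\sum_l\Tr\Big(\frac12F_l^2-\frac23X_lF_l\Big)
\]
of \cite{Mye99,ARS00}. Representations of $\mathfrak{su}(2)$, for which
$F_l=X_l$, are critical points. Among them the irreducible one, the fuzzy
sphere, has the lowest value, $-N(N^2-1)/24$. We can now compare it with
all other matrices.

\begin{corollary}\label{cor:myers}
The infimum of $V$ over all triples of hermitian $N\times N$ matrices is
$-(1+o(1))N^3/24$. Suppose that $V(X^N)/N^3\to-1/24$, and put
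$Y^N=2X^N/N$. Then, along a subsequence and after translations, $T_{Y^N}$
converges to the unit sphere and $\mu_{Y^N}$ to its uniform probability
measure.
\end{corollary}

\begin{proof}
For $Y=2X/N$ one has
\[
 \frac{V(X)}{N^3}=\frac{E(Y)}{128\pi^2}-\frac{\Vol(Y)}{8\pi} .
\]
Consider a sequence with $V\leq0$. Theorem \ref{thm:iso}(i) gives
$E(Y)\leq cE(Y)^{3/4}$, so $E(Y)$ is bounded. Pass to a subsequence with
$E(Y)\to(4\pi s^2)^2$, where $s\geq0$, and with $A(Y)\to a$ and
$\Vol(Y)\to v$. Then $a\leq4\pi s^2$, and $v\leq4\pi s^3/3$ by Theorem
\ref{thm:iso}(ii). Thus
\[
 \lim V/N^3\geq\frac{s^4}8-\frac{s^3}6\geq-\frac1{24} .
\]
The fuzzy sphere attains this bound. Equality forces $s=1$, $v=4\pi/3$ and
$a=4\pi$, so Theorem \ref{thm:iso}(iii) applies. By Theorem
\ref{thm:gamma}(ii) the limit satisfies
$\Ec(\mu,T)\leq16\pi^2=\M(T)^2$, and \eqref{eq:rho} identifies $\mu$.
\end{proof}

\section{Time evolution and change of topology}\label{sec:time}

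The classical equations of motion of the matrix membrane \cite{Hop82} are
\begin{equation}\label{eq:motion}
 \ddot X_j=-4\pi^2N^2\sum_k[[X_j,X_k],X_k] .
\end{equation}
They conserve the energy $N^{-1}\sum_j\Tr\dot X_j^2+E(X)$, so their
solutions exist for all time, whereas a smooth membrane may pinch or
collide with itself. The limit of the matrices remains a closed surface
with integer multiplicities through all such events.

\begin{proposition}
Let $X^N(t)$, $N\to\infty$, be solutions of \eqref{eq:motion} with energy
at most $e$. There is a subsequence along which
$(\mu_{X^N(t)},T_{X^N(t)})\to(\mu_t,T_t)$ for every $t\in\R$. Each $T_t$
is an integral cycle, $\Ec(\mu_t,T_t)\leq e$, and $\mu_t(f)$ and
$T_t(\vphi)$ are Lipschitz in $t$ for all test functions and forms.
\end{proposition}

\begin{proof}
With constants depending on $e$, we have $\|\dot X_j\|_2\leq c\sqrt N$ and
$\|F\|_2\leq c/\sqrt N$. The derivative
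$\frac d{dt}f(X)=\sum_j\DD_jf(\dot X_j)$ has Hilbert--Schmidt norm at most
$c\sqrt N$, and \eqref{eq:D} gives $\|[f(X),X_k]\|_2\leq c/\sqrt N$. Hence
$\frac d{dt}\mu_X(f)$ and
\[
 \frac d{dt}\Tr(f(X)F_{jk})=\Tr\Big(F_{jk}\frac d{dt}f(X)\Big)
 -i\Tr\big(\dot X_j[X_k,f(X)]\big)-i\Tr\big(\dot X_k[f(X),X_j]\big)
\]
are bounded uniformly in $N$ and $t$. Apply the Arzel\`a--Ascoli theorem,
a diagonal argument, and Theorem \ref{thm:gamma}(ii) at each time.
\end{proof}

\noindent We make no claim about an equation of motion for $(\mu_t,T_t)$.

\section{Comparison with the $C$-algebras}\label{sec:Calg}

Let $C$ be a real polynomial on $\R^3$. For a noncommutative polynomial
$p$, let $\bar p$ be its commutative image. Choose $\phi_l$ with
$\bar\phi_l=\partial_lC$ and consider the relations
\begin{equation}\label{eq:Calg}
 [X_2,X_3]=i\hbar\phi_1(X),\quad[X_3,X_1]=i\hbar\phi_2(X),\quad[X_1,X_2]=i\hbar\phi_3(X).
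\end{equation}
The genus $g$ algebras of \cite{ABHHS07} are of this form, with
$C=\frac12(P(y_1)+y_2^2)^2+\frac12y_3^2$ up to a constant and
$\deg P=2g$. A \emph{leaf} is a connected component of a level set of $C$
in $\{\nabla C\neq0\}$. We orient it by $\nabla C$. Its symplectic area
form is $\omega_L=dA/|\nabla C|$.

\begin{theorem}\label{thm:Calg}
Let $X^n$ be hermitian solutions of \eqref{eq:Calg} of sizes $N_n$, with
positive parameters $\hbar_n\to0$. Assume that $\|X_j^n\|$ and
$\hbar_nN_n$ are bounded. Then there are a subsequence, at most countably
many bounded leaves $L$, positive integers $k_L$, and a compactly
supported finite positive measure $\nu_0$ on $\{\nabla C=0\}$ such that
\[
 T_{X^n}(\vphi)\to\sum_Lk_L\int_L\vphi,\qquad
 2\pi\hbar_n\Tr p(X^n)\to\sum_Lk_L\int_L\bar p\,\omega_L+\int\bar p\,d\nu_0
\]
for every test form $\vphi$ and every noncommutative polynomial $p$.
\end{theorem}

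\begin{proof}
Since $F_l^n=\hbar_n\phi_l(X^n)$, the sequence is semiclassical. Pass to a
subsequence with $T_{X^n}\to T$ and $2\pi\hbar_nN_n\mu_{X^n}\to\nu$. The
classes $[X_j^n]\in\mathcal{Q}$ commute. As in Lemma \ref{lem:limit}(iii),
$\Pi$ is their joint functional calculus. Hence $\nu$ has compact support,
and $[p(X^n)]=\Pi(\chi\bar p)$ for a cutoff $\chi$ equal to $1$ on a large
ball. It follows that
\[
 2\pi\hbar_n\Tr p(X^n)\to\int\bar p\,d\nu,\qquad\vec T=(\nabla C)\,\nu .
\]
By Theorem \ref{thm:three}, $(\nabla C)\nu=-\nabla u$ with $u$
integer-valued.

Near a regular point of $C$, choose a coordinate box in which $C$ is one
of the coordinates. The derivatives of $u$ along the level sets vanish, so
$u$ is a function of $C$ in this box. This function is non-increasing
because $\nu\geq0$, and it is integer-valued. In a smaller box we
therefore have $\nu=\sum_ik_i\,\delta(C-s_i)$, a finite sum with positive
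integers $k_i$. By the coarea formula, $\delta(C-s)$ is the measure
$dA/|\nabla C|$ on $\{C=s\}$. The jump of $u$ is locally constant along a
level set, hence constant on each leaf. Countably many boxes cover the
regular set. Finally, let $\nu_0$ be the restriction of $\nu$ to the
critical set; it does not contribute to $T$.
\end{proof}

\noindent With $p=1$ this is a Bohr--Sommerfeld condition on the
dimension. With $p$ a polynomial in $X_1$ it gives the limiting density of
the eigenvalues that were computed numerically in
\cite[Section 5]{ABHHS07}. Both statements hold in every genus and on
singular level sets.

The explicit torus representations of \cite{ABHHS07} confirm the
normalization. For $P(y_1)=y_1^2-b$, a toral leaf has the parametrization
$y_1+iy_2=e^{i\alpha}\sqrt{b+r\cos\beta}$, $y_3=r\sin\beta$, with
$0<r<b$. Its area form is $\frac12d\alpha\,d\beta$, of total area
$2\pi^2$. The single loop representations of dimension $N$ on this leaf
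have $\hbar=\tan(\pi k/N)$, with $k$ coprime to $N$. For fixed $k$ we get
$2\pi\hbar N\to2\pi^2k$, so $k_L=k$. Every positive multiplicity thus
occurs, even for irreducible representations.

\end{document}
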